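\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\bG}{\mathbf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Vhyp}{V_{\mathrm{hyp}}}
\newcommand{\Vher}{V_{\mathrm{her}}}
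\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1.}}

\title[Furstenberg groups of disordered wires]{Furstenberg groups and vanishing Lyapunov exponents of disordered wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider block Jacobi operators built from independent cells, with invertible hopping matrices and an arbitrary joint law of hopping and potential.
Outside a finite set of energies the Furstenberg group is reductive, and its representation splits into a hyperbolic part and a part of Hermitian type.
The simple factors acting on the second part are those on Satake's list, and every entry of the list occurs.
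It follows that the number of zero Lyapunov exponents equals the least number of propagating modes in a periodic configuration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Send a wave of energy $E$ along a long disordered wire with $W$ channels.
The transmission through the wire is governed by $W$ numbers $\gamma_1(E)\geq\dots\geq\gamma_W(E)\geq0$, the non-negative Lyapunov exponents of a product of random symplectic matrices.
A positive exponent means that a channel is exponentially attenuated.
When $W=1$ and the disorder is non-trivial, Furstenberg's theorem gives positivity apart from exceptional energies.
When $W>1$, exponents can vanish or coincide on whole intervals of energies.
This paper determines the ways in which that can happen.

\parhead{The model}
A \emph{site} is a pair $(A,B)\in\GL_W(\R)\times\Sym_W(\R)$, and a \emph{cell} is a finite non-empty string of sites.
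Let $\mu$ be a probability measure on cells, with support $\cB$, such that
\[
\int\sum_{(A,B)\text{ in }b}\big(1+\log^+\|A\|+\log^+\|A^{-1}\|+\log^+\|B\|\big)\,d\mu(b)<\infty .
\]
Laying independent cells along $\Z$ gives the operator
\[
(H\psi)_k=A_k\psi_{k+1}+B_k\psi_k+A_{k-1}^t\psi_{k-1}.
\]
This covers independent sites, random polymers, and finite-state Markov chains, which can be cut at their returns to a fixed state.
Complex Hermitian blocks are included by regarding $\C^W$ as $\R^{2W}$.

The equation $H\psi=z\psi$ propagates the vector $(\psi_k,A_{k-1}^t\psi_{k-1})$ across a site by the symplectic matrix
\begin{equation}\label{eq:Q}
Q_{A,B}(z)=\begin{pmatrix}A^{-1}(z-B)&-A^{-1}\\ A^t&0\end{pmatrix}.
\end{equation}
A \emph{word} $w$ is a finite non-empty concatenation of cells from $\cB$.
Write $T_w(z)$ for the product of the matrices \eqref{eq:Q} along $w$.
For real $E$ it acts on $V=\R^{2W}$.
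By the \emph{Furstenberg group} $G_E$ we mean the Zariski closure of the group generated by the $T_w(E)$.
The Lyapunov exponents are the $2W$ exponents $\pm\gamma_j(E)$ of the product of $T_b(E)$ over independent cells $b$.

\parhead{Earlier work}
Goldsheid and Margulis \cite{GM} proved that the exponents are distinct and non-zero when $G_E=\Sp_{2W}$, and verified this for the Anderson model on a strip.
For identity hopping, Goldsheid \cite{G95} obtained the same group whenever the potentials act irreducibly and two of them differ by a matrix of rank one.
Macera and Sodin \cite{MS} extended this to random hopping that is independent of the potential and satisfies an algebraic condition, and proved localization.
Other models have been treated one at a time; see Chapman--Stolz \cite{CS}, Boumaza--Zalczer \cite{BZ}, and the survey of Boumaza \cite{Bou}.

Two mechanisms are known to force zero exponents on an interval in a fully disordered wire.
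The first is an imbalance between right and left movers, with group $\mathrm U(p,q)$ and $p\neq q$.
The second is odd time reversal with an odd number of channels, with group $\mathrm{SO}^*(2n)$.
They are reviewed by Evers and Mirlin \cite[\S V]{EM}.
Rigorous results are due to Sadel and Schulz-Baldes \cite{SSB} and to Ludwig, Schulz-Baldes and Stolz \cite{LSS}.
These works prescribe a symmetry class and assume that the disorder is rich enough within it.
They leave open what the Furstenberg group and the Lyapunov spectrum can be for a general distribution, and whether there are other mechanisms.

\subsection{The main result}
We answer these questions outside a finite set of energies.
The answer for zero exponents can be stated without any group theory.

\begin{theorem}\label{thm:zero}
There is a finite set $F\subset\R$, depending only on $\cB$, with the following property.
For $E\notin F$, the number of zero Lyapunov exponents equals
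\[
N(E)=\min_w\ \#\{\text{eigenvalues of $T_w(E)$ on the unit circle}\},
\]
where $w$ runs over all words and eigenvalues are counted with multiplicity.
The function $N$ is constant on each component of $\R\setminus F$.
\end{theorem}

It follows from a classification of the groups.
Let $\fs_E$ be the derived algebra of $\Lie G_E$.

\begin{theorem}\label{thm:groups}
For $E\notin F$ the group $G_E$ is reductive, and $V$ is the symplectically orthogonal sum of two invariant subspaces $\Vhyp$ and $\Vher$ with these properties.
\begin{enumerate}
\item[(i)] On $\Vhyp$, no $T_w(E)$ has an eigenvalue on the unit circle, and no Lyapunov exponent is zero.
\item[(ii)] On $\Vher$, the center of $\Lie G_E$ acts with imaginary eigenvalues.
On each $\fs_E$-irreducible constituent of $\Vher\otimes\C$, at most one non-compact simple factor of $\fs_E$ acts non-trivially.
If there is one, it acts by a multiple of a representation in Table~\ref{tab}.
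\item[(iii)] Each copy of a representation in Table~\ref{tab} contributes exactly the exponents shown there, together with the negatives of the positive ones.
The remaining constituents of $\Vher\otimes\C$ contribute only zero exponents.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{llccc}
\hline
Algebra&Representation&Distinct positive&Multiplicity&Zero\\[-4pt]
&&exponents&of each&exponents\\
\hline
$\fsp(2n,\R)$&standard&$n$&$1$&$0$\\
$\su(p,q)$, $p\geq q$&standard or dual&$q$&$1$&$p-q$\\
$\su(p,1)$&$\Lambda^k$, $1<k<p$&$1$&$\binom{p-1}{k-1}$&$\binom{p-1}{k}+\binom{p-1}{k-2}$\\
$\so^*(2n)$, $n\geq3$&standard&$\lfloor n/2\rfloor$&$2$&$2n-4\lfloor n/2\rfloor$\\
$\so(n,2)$, $n\geq3$&(half-)spin, $\dim=d$&$2$&$d/4$&$0$\\
\hline
\end{tabular}
\medskip
\caption{Complex irreducible representations and their Lyapunov spectra.}\label{tab}
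\end{table}

No entry can be removed.

\begin{theorem}\label{thm:realize}
For each pair $(\fs,\rho)$ in Table~\ref{tab} there is a model with three cells, each of two sites, such that the following holds for all but finitely many $E\in(-2,2)$.
We have $V=\Vher$, and $V\otimes\C$ has a $G_E$-invariant summand on which $\fs_E$ acts through the representation $\rho$ of $\fs$.
\end{theorem}

In particular, the exterior powers of $\su(p,1)$ give a third family of perfectly conducting channels, and there is no fourth.
The only other zero exponents come from constituents on which the transfer matrices stay bounded.

The list of representations is Satake's \cite{Sat}.
Filip \cite{Fil} used it to classify the monodromy and the zero exponents of the Kontsevich--Zorich cocycle.
We use his way of passing from the list to a count of zero exponents, and his computation of the restricted weights.
In that setting, reductivity and a compatible complex structure are supplied by a variation of Hodge structure.
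Here both have to be constructed, and this is the main work of the paper.

\subsection{Some consequences}
Let $H_w$ be the periodic operator obtained by repeating the word $w$.

\begin{corollary}
\begin{enumerate}
\item[(i)] The set of energies with a zero Lyapunov exponent is a finite union of intervals and points.
Outside $F$ it coincides with $\bigcap_w\sigma(H_w)$.
\item[(ii)] Suppose that cells are single sites.
Suppose also that the differences $B'-B$, over pairs $(A,B),(A,B')\in\cB$, span a space containing an invertible matrix.
Then no exponent vanishes for $E\notin F$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:zero}, since $E\in\sigma(H_w)$ exactly when $T_w(E)$ has an eigenvalue on the unit circle.

For (ii), we have $Q_{A,B}^{-1}Q_{A,B'}=\left(\begin{smallmatrix}1&0\\B'-B&1\end{smallmatrix}\right)$.
So $\Lie G_E$ contains a matrix $X$ of rank $W$ with $X^2=0$.
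Being nilpotent, $X$ lies in $\fs_E$.
The semisimple element of an $\mathfrak{sl}_2$-triple through $X$ has only the eigenvalues $\pm1$ on $V$.
Hence $\fs_E$ has no zero restricted weight on $V$, and Theorem~\ref{thm:count} below shows that no exponent vanishes.
\end{proof}

\subsection{Outline of the paper}
Section~\ref{sec:positivity} contains the central argument.
Every word yields an element of the Lie algebra of the Furstenberg group at a generic energy.
This element is found at $z=\infty$ and continued analytically to the real axis, where its imaginary part is a non-negative Hamiltonian (Proposition~\ref{prop:key}).
Reductivity follows from the same analysis.

Section~\ref{sec:classify} turns a non-negative element into a complex structure normalizing the Lie algebra, so that Satake's classification applies.
Section~\ref{sec:exponents} computes the exponents on the two summands.
Section~\ref{sec:wires} constructs the examples and assembles the proofs.

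\parhead{Some general remarks}
Write vectors as $x=(u,v)$ with $u,v\in\C^W$.
We use the symplectic form and the Hermitian form
\[
\omega(x,x')=u^tv'-v^tu',\qquad h(x)=\tfrac1{2i}\,\omega(x,\bar x)=\im(\bar v^tu).
\]
A subspace $U\subset\C(z)^m$ is a rational map to a Grassmannian, so it extends to a holomorphic subbundle over all of $\C$.
We write $U(z)$ for its fibers.
If $U$ is defined over $\R(z)$ and $E$ is real, then $U(E)$ denotes the real fiber.

\section{Positivity from periodic words}\label{sec:positivity}

\subsection{Motivation}
Take $W=1$ and the single site $(1,0)$.
For $\im z>0$ the transfer matrix has one expanding and one contracting eigenvalue.
Let $\nu(z)$ act by $+1$ on the first eigenline and by $-1$ on the second.
It spans the Lie algebra of the Zariski closure of the transfer matrix.

Now let $z$ tend to a real energy $E$.
If $|E|>2$, the limit of $\nu$ is real.
If $|E|<2$, the two eigenlines are complex conjugate, and $i\nu(E)$ is a real rotation whose Hamiltonian is definite.
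We shall see that in general the hyperbolic eigenvalues contribute to the real part of $\nu$, and the propagating ones to its imaginary part.

\subsection{Setup}
Let $\Gamma\subset\Sp_{2W}(\R[z])$ be the group generated by the matrices $T_w(z)$.
Let $\bG$ be its Zariski closure, an algebraic group over $\R(z)$, and let $\fg$ be its Lie algebra.
Each $T_w(z)$ normalizes the fiber $\fg(z)$.

If $(u',v')=Q_{A,B}(z)(u,v)$, then
\begin{equation}\label{eq:flux}
h(u',v')=h(u,v)+\im z\cdot|u|^2,\qquad v=(z-B)u-Au'.
\end{equation}
For a word $w$ with sites $(A_k,B_k)$, $0\leq k<n$, put
\[
s(w)=\sum_{k=0}^{n-1}\frac1{1+\|A_k\|+\|B_k\|}.
\]

\begin{lemma}\label{lem:basic}
Let $w$ be a word with $n$ sites.
\begin{enumerate}
\item[(i)] If $z\notin\R$, then $T_w(z)$ has no eigenvalue on the unit circle.
If $\im z>0$, then $h$ is positive definite on the sum $L_w^+(z)$ of the generalized eigenspaces with $|\lambda|>1$.
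\item[(ii)] If $\im z>0$, every eigenvalue with $|\lambda|>1$ satisfies
\[
\log|\lambda|\geq\frac{\im z}{8(1+|z|)}\,s(w).
\]
\item[(iii)] As $z\to\infty$, exactly $W$ eigenvalues have modulus comparable to $|z|^n$, and the other $W$ have modulus comparable to $|z|^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conjugation we may assume $\im z>0$ in (i).
Repeat $w$ periodically, and let $x_k=(u_k,v_k)$, $k\in\Z$, be the trajectory of a vector $x_0\neq0$.
Put $h_k=h(x_k)$.
By \eqref{eq:flux}, two consecutive $u_k$ cannot both vanish, and
\[
h_{k+2}-h_k=\im z\,(|u_k|^2+|u_{k+1}|^2)>0.
\]
So $h_k$ is not periodic, which excludes eigenvalues of modulus one.
If $x_0\in L_w^+(z)$, then $x_k\to0$ as $k\to-\infty$, and hence every $h_k$ is positive.
This proves (i).

For (ii), let $x_0$ be an eigenvector.
The second identity in \eqref{eq:flux} gives
\[
h_k\leq|u_k||v_k|\leq(|z|+\|A_k\|+\|B_k\|)(|u_k|^2+|u_{k+1}|^2).
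\]
Thus $h_{k+2}/h_k\geq1+\delta_k$, where $\delta_k=\im z/(|z|+\|A_k\|+\|B_k\|)\leq1$.
The product of these ratios over a period is $|\lambda|^4$.
Now use $\log(1+\delta_k)\geq\delta_k/2$.

For (iii), $z^{-n}T_w(z)$ tends to $\operatorname{diag}(A_{n-1}^{-1}\cdots A_0^{-1},0)$.
This accounts for $W$ eigenvalues.
The others are their inverses, since $T_w(z)$ is symplectic.
\end{proof}

Call $\xi\in\fsp(V)$ \emph{non-negative} if $\omega(x,\xi x)\geq0$ for all $x\in V$.
The bilinear form $\omega(x,\xi x')$ is symmetric, and its radical is $\ker\xi$.

For a word $w$, let $F_w\subset\C$ be the finite set where $T_w(z)$ has fewer distinct eigenvalues than at a general point.

\begin{proposition}[Key Proposition]\label{prop:key}
Let $w$ be a word and let $E\in\R\setminus F_w$.
\begin{enumerate}
\item[(i)] An eigenvector $x$ of $T_w(E)$ with eigenvalue of modulus one has $h(x)\neq0$.
\item[(ii)] There is a non-negative element $\xi_w(E)\in\fg(E)$ whose kernel, after complexification, is the sum of the generalized eigenspaces of $T_w(E)$ with $|\lambda|\neq1$.
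\end{enumerate}
\end{proposition}

Part (i) is a standard fact of Krein theory \cite{YS}.
The point is that the element in (ii) belongs to $\fg(E)$.
The first step below reads off a cocharacter with two weights from the valuations of eigenvalues; compare the role of such cocharacters in \cite{Ser}.

\subsection{Proof of Proposition~\ref{prop:key}}
For $\im z>0$, let $\nu(z)$ act by $+1$ on $L_w^+(z)$ and by $-1$ on the sum of the other generalized eigenspaces.
By Lemma~\ref{lem:basic}(i), $\nu$ is holomorphic on the upper half-plane.

\medskip\noindent\textbf{Step 1:} $\nu(z)\in\fg(z)$ whenever $\im z>0$.

On the region $\{\im z>0,\ |z|>R\}$ with $R$ large, the distinct eigenvalues $\lambda_j(z)$ and the spectral projections $\Pi_j(z)$ are holomorphic algebraic functions.
Their entries generate a finite extension $K$ of $\C(z)$.
By Lemma~\ref{lem:basic}(iii), $|\lambda_j(z)|\asymp|z|^{\varepsilon_jn}$ with $\varepsilon_j=\pm1$, and $\nu=\sum\varepsilon_j\Pi_j$ on this region.

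The semisimple part $\sum\lambda_j\Pi_j$ of $T_w$ lies in $\bG(K)$.
The Zariski closure of the cyclic group it generates has Lie algebra
\[
\Big\{\sum a_j\Pi_j:\ \sum k_ja_j=0\text{ for all }(k_j)\text{ in $\Z$ with }\prod\lambda_j^{k_j}=1\text{ in }K\Big\}.
\]
If $\prod\lambda_j^{k_j}=1$ identically, then the growth at infinity forces $\sum k_j\varepsilon_j=0$.
Hence $\nu\in\fg\otimes K$.
The condition $\nu(z)\in\fg(z)$ is analytic and holds on an open set, so it holds on the whole upper half-plane.

\medskip\noindent\textbf{Step 2:} Passing to the real axis.

As $E\notin F_w$, the distinct eigenvalues $\lambda_j$ and their projections $\Pi_j$ are holomorphic on a disc around $E$.
Let $\varepsilon_j$ be the sign of $\log|\lambda_j|$ on the upper half of the disc.
By Step 1 and continuity,
\[
\nu:=\sum\varepsilon_j\Pi_j(E)\in\fg(E)\otimes\C .
\]
Complex conjugation takes $\Pi_j(E)$ to the projection for the eigenvalue $\overline{\lambda_j(E)}$.
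If $|\lambda_j(E)|\neq1$, that eigenvalue has the same sign $\varepsilon_j$.
If $|\lambda_j(E)|=1$, it is the value at $E$ of the branch $1/\lambda_j$, whose sign is $-\varepsilon_j$.
Therefore
\[
\xi_w(E):=\tfrac i2(\nu-\bar\nu)=i\sum_{|\lambda_j(E)|=1}\varepsilon_j\Pi_j(E)
\]
is an element of the real Lie algebra $\fg(E)$, and it has the required kernel.

\medskip\noindent\textbf{Step 3:} Positivity.

Let $P$ be the sum of the images of those $\Pi_j(E)$ with $|\lambda_j(E)|=1$ and $\varepsilon_j=1$.
It is a limit of subspaces of $L_w^+(z)$, so $h\geq0$ on $P$.
The form $\omega$ pairs the generalized eigenspaces for $\lambda$ and $\lambda^{-1}$ perfectly, and all other pairs trivially.
So it pairs $P$ perfectly with $\bar P$, which means that $h$ is non-degenerate on $P$.
Hence $h$ is positive definite on $P$ and negative definite on $\bar P$.
This proves (i).

Write a real vector as $x=p+\bar p+y$, with $p\in P$ and $y\in\ker\xi_w(E)$.
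Then
\[
\omega(x,\xi_w(E)x)=\omega(p+\bar p,\,ip-i\bar p)=4h(p)\geq0.
\]
This proves (ii).\qed

\subsection{Complete reducibility}

\begin{proposition}\label{prop:reductive}
The group $\bG$ is reductive.
\end{proposition}

\begin{proof}
Suppose that the Lie algebra $\fu$ of the unipotent radical is non-zero.
In $\R(z)^{2W}$, the sum of the images of the elements of $\fu$ is the symplectic orthogonal of their common kernel.
By Engel's theorem, these two subspaces meet in a non-zero subspace $U$.
It is isotropic and $\bG$-invariant.

Fix a word $w$, and let $p(z,\lambda)$ be the characteristic polynomial of $T_w(z)$ on $U$.
It is a monic factor of the full characteristic polynomial, so it lies in $\R[z,\lambda]$.
By Lemma~\ref{lem:basic}(iii) it has positive degree in $z$.
So for all but finitely many $\lambda$ on the unit circle, the equation $p(z,\lambda)=0$ has a solution $z$.
This produces infinitely many values of $z$, and they are real by Lemma~\ref{lem:basic}(i).

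Choose one such value $E$ outside $F_w$.
Then $U(E)\otimes\C$ contains an eigenvector $x$ of $T_w(E)$ with eigenvalue of modulus one.
Since $U(E)$ is real and isotropic, $h(x)=0$.
This contradicts Proposition~\ref{prop:key}(i).
\end{proof}

\section{Classifying the Furstenberg group}\label{sec:classify}

\subsection{Specializing the energy}
Let $\bG^\circ$ be the identity component of $\bG$, and put $\Gamma^\circ=\Gamma\cap\bG^\circ$.
Then $\Gamma^\circ$ has finite index in $\Gamma$ and is Zariski dense in $\bG^\circ$.

A connected reductive group over $\R(z)$ spreads out to a reductive group scheme over a Zariski open subset of the line \cite[\S3.1]{Con}.
So for all but finitely many $z$, the equations of $\bG^\circ$ define a connected reductive group $\bG^\circ_z$ with Lie algebra $\fg(z)$.
It contains the specialization $\Gamma^\circ(z)$.

The group $G_E$ may be smaller than the generic one on a dense set of energies, because eigenvalues may become roots of unity.
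The next result says that, with finitely many exceptions, only the center is affected.
The argument is the usual proof that Zariski density is an open condition in characteristic zero; compare \cite{BGGT}.

\begin{proposition}\label{prop:special}
For all but finitely many real $E$,
\[
[\fg(E),\fg(E)]\subset\Lie G_E\subset\fg(E).
\]
In particular, $G_E$ is reductive and $\fs_E=[\fg(E),\fg(E)]$.
\end{proposition}

\begin{proof}
The second inclusion holds because $\Gamma^\circ(E)\subset\bG_E^\circ$.

By Jordan's theorem there is an integer $j$ such that every finite subgroup of $\GL_m(\C)$, $m\leq4W^2$, has an abelian subgroup of index at most $j$.
The irreducible representations of such a group have dimension at most $j$.
Consider the representation
\[
R=\bigoplus_{k=1}^{j}\End(\C^{2W})^{\otimes k}.
\]
Let $\mathcal A$ be the $\C(z)$-span of $\Gamma^\circ$ in $\End(R)\otimes\C(z)$.
By Zariski density, it is also the unital algebra generated by $\fg$.
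The fiber $\mathcal A(E)$ is an algebra containing the action of $\fg(E)$, and so it contains the image of $\bG_E^\circ$.
A basis of $\mathcal A$ chosen from $\Gamma^\circ$ remains a basis of $\mathcal A(E)$ for all but finitely many $E$.
For those $E$, the complex Zariski closure $L$ of $\Gamma^\circ(E)$ has the same invariant subspaces in $R$ as $\bG_E^\circ$.

In particular, $\Lie L$ is an ideal of $\fg(E)\otimes\C$.
Suppose that it omits a simple factor $\mathfrak f$.
Then $L$ acts on $\mathfrak f$ through a finite group.
But $\mathfrak f^{\otimes j}\subset R$ contains an irreducible $\bG_E^\circ$-module whose highest weight is $j$ times the highest root.
This module has dimension at least $2j+1$ and is irreducible under $L$, a contradiction.
\end{proof}

\subsection{The two summands}
For real $E$, let $C(E)$ be the convex cone of non-negative elements of $\fg(E)$.
Define
\[
\Vhyp(E)=\bigcap_{\xi\in C(E)}\ker\xi,\qquad\Vher(E)=\Vhyp(E)^\perp,
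\]
where $\perp$ is taken with respect to $\omega$.
Both spaces are invariant under the normalizer of $\fg(E)$ in $\Sp(V)$, and hence under $G_E$.

The next statement is a linear form of the relation between invariant convex cones and Hermitian Lie algebras found by Vinberg \cite{Vin} and Paneitz \cite{Pan}.

\begin{proposition}\label{prop:J}
Let $E$ be a real energy at which $\bG_E^\circ$ is defined and reductive.
Then $V=\Vhyp\oplus\Vher$.
Let $\fg'$ be the image of $\fg(E)$ in $\fsp(\Vher)$.
There are a complex structure $J\in\fsp(\Vher)$ and a Cartan decomposition $\fg'=\fk\oplus\fp$ such that:
\begin{enumerate}
\item[(i)] $\omega(x,Jx)>0$ for $x\neq0$, and $J$ commutes with $\fk$ and anticommutes with $\fp$;
\item[(ii)] $[J,\fg']\subset\fg'$;
\item[(iii)] the center of $\fg'$ lies in $\fk$.
\end{enumerate}
\end{proposition}

\begin{proof}
The kernel of a sum of non-negative elements is the intersection of their kernels.
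So there is $\xi\in C(E)$ with $\ker\xi=\Vhyp$.
Since $\fg(E)$ acts semisimply, $\Vhyp$ has an invariant complement.
The element $\xi$ is invertible on this complement, which therefore equals $\xi V=(\ker\xi)^\perp=\Vher$.

We now work on $\Vher$, where $\omega(x,\xi x)$ is positive definite.
The one-parameter group generated by $\xi$ preserves this form, so it has compact closure.
By Mostow's theorem \cite{Mos}, some Cartan involution of $\Sp(\Vher)$ restricts to a Cartan involution of the image of $\bG_E^\circ$.
Maximal compact subgroups of that image are conjugate, so we may arrange that the involution fixes $\xi$.
A Cartan involution of the symplectic group is conjugation by a complex structure $J$ with $\omega(x,Jx)>0$.
This gives (i), with $\xi\in\fk$.

The operator $J^{-1}\xi$ commutes with $J$.
It is symmetric and positive for the inner product $\omega(x,Jx')$.
Hence the eigenvalues of $\xi$ on $V^\pm=\ker(J\mp i)$ lie in $\pm i\R_{>0}$.

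An element $X\in\fp\otimes\C$ is a sum $X^++X^-$ with $X^\pm\in\Hom(V^\mp,V^\pm)$.
The eigenvalues of $\ad\xi$ on $\Hom(V^\mp,V^\pm)$ lie in $\pm i\R_{>0}$.
As $\fp\otimes\C$ is stable under $\ad\xi$, it contains $X^+$ and $X^-$ separately.
So it contains $[J,X]=2i(X^+-X^-)$, which proves (ii).

Finally, $\ad\xi$ is injective on $\fp$, and the center is stable under the Cartan involution.
This proves (iii).
\end{proof}

\subsection{Satake's list}
We use the following classification \cite{Sat}; see also \cite[\S1.3]{Del} and \cite[\S3.2]{Fil}.

\begin{theorem}[Satake]\label{thm:satake}
Let $\fs=\fk\oplus\fp$ be a Cartan decomposition of a non-compact simple real Lie algebra.
Let $Z\in\fk$ be such that $\ad Z$ vanishes on $\fk$ and has eigenvalues $\pm2i$ on $\fp\otimes\C$.
The pairs $(\fs,\rho)$, with $\rho$ a complex irreducible representation on which such a $Z$ has exactly two eigenvalues, are those in the first two columns of Table~\ref{tab}.
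\end{theorem}

\begin{corollary}\label{cor:list}
Part \textup{(ii)} of Theorem~\ref{thm:groups} holds for all but finitely many $E$.
\end{corollary}

\begin{proof}
The claim about the center follows from Propositions~\ref{prop:special} and~\ref{prop:J}(iii).

Let $\fs'=[\fg',\fg']$, which is the image of $\fs_E$.
The derivation $\ad J$ of $\fs'$ is inner.
So $J=\sum Z_k+J'$, where $Z_k$ lies in the $k$-th simple factor of $\fs'$ and $J'$ commutes with $\fs'$.
The element $Z_k$ is zero for a compact factor.
For a non-compact factor it is as in Theorem~\ref{thm:satake}.

Every irreducible constituent $M$ of $\Vher\otimes\C$ occurs in an eigenspace of $J'$.
Since $J$ has only the eigenvalues $\pm i$, the element $\sum Z_k$ has at most two eigenvalues on $M$.
Now $M$ is a tensor product of irreducible representations of the simple factors.
Each non-compact factor that acts non-trivially contributes at least two distinct imaginary eigenvalues of $Z_k$.
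Two such factors would give at least three eigenvalues of the sum.
So there is at most one, and Theorem~\ref{thm:satake} applies to it.
\end{proof}

\section{The Lyapunov spectrum on each summand}\label{sec:exponents}

We need two results about products of random matrices with a finite logarithmic moment.

The first is due to Guivarc'h--Raugi \cite{GR} and Goldsheid--Margulis \cite{GM}; see \cite[Chapter 10]{BQ}.
Let $G$ be a connected reductive real algebraic group, and let $\fa\subset\Lie G$ be a Cartan subspace.

\begin{theorem}\label{thm:regular}
If the support of the law generates a Zariski dense subgroup of $G$, there is a vector $\Lambda$ in the open Weyl chamber of $\fa$ with the following property.
In any algebraic representation of $G$, the Lyapunov exponents are the values at $\Lambda$ of the weights of $\fa$, with their multiplicities.
\end{theorem}

This also applies when the Zariski closure is not connected.
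Indeed, stop the product at its first return to the identity component.
The return time has finite mean, and the new law has a finite logarithmic moment and is Zariski dense in the identity component.
All exponents are multiplied by the mean return time.

The second result is due to Morris \cite{Mor}.

\begin{theorem}\label{thm:morris}
Let $\operatorname{spr}$ denote the spectral radius.
Almost surely,
\[
\limsup_{n\to\infty}\frac1n\log\operatorname{spr}(g_n\cdots g_1)
\]
equals the top Lyapunov exponent.
\end{theorem}

\subsection{The Hermitian summand}\label{sub:her}
Let $E$ be outside the finite exceptional sets of Section~\ref{sec:classify}.
Apply Theorem~\ref{thm:regular} to $G_E$.
The central part of $\fa$ acts on $\Vher$ with eigenvalues that are both real and imaginary, so it acts trivially.
Hence only the restricted weights of the non-compact simple factors matter.

These weights are computed in \cite[\S4.2 and \S5.1]{Fil}.
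Choose coordinates in which the open Weyl chamber of a factor of real rank $r$ is $f_1>\dots>f_r>0$.
With multiplicities counted over $\C$, the weights are as follows.
\begin{enumerate}
\item[(a)] For $\fsp(2n,\R)$ they are $\pm f_1,\dots,\pm f_n$, each simple.
\item[(b)] For the standard representation of $\su(p,q)$ or its dual they are $\pm f_1,\dots,\pm f_q$, each simple, and $0$ with multiplicity $p-q$.
\item[(c)] For $\Lambda^k$ of $\su(p,1)$ they are $\pm f_1$, each with multiplicity $\binom{p-1}{k-1}$, and $0$ with multiplicity $\binom{p-1}{k}+\binom{p-1}{k-2}$.
\item[(d)] For $\so^*(2n)$ they are $\pm f_1,\dots,\pm f_{\lfloor n/2\rfloor}$, each double, and a double weight $0$ if $n$ is odd.
\item[(e)] For a spin or half-spin representation of $\so(n,2)$ they are the four weights $\frac12(\pm f_1\pm f_2)$, with equal multiplicities.
\end{enumerate}
In each case, distinct weights take distinct values on the open chamber, and non-zero weights take non-zero values.
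This proves part (iii) of Theorem~\ref{thm:groups}.

\subsection{The hyperbolic summand}
The orthogonal projection onto $\Vhyp(E)$ is a semialgebraic function of $E$, because $\fg(E)$ is rational in $E$.
So it is real-analytic outside a finite set \cite{BCR}.

\begin{proposition}\label{prop:hyp}
For all but finitely many real $E$ there is $c>0$ such that, for every word $w$, every eigenvalue $\lambda$ of $T_w(E)$ on $\Vhyp(E)$ satisfies
\[
\big|\log|\lambda|\big|\geq c\,s(w).
\]
No Lyapunov exponent on $\Vhyp(E)$ is zero.
\end{proposition}

\begin{proof}
Suppose that $\Vhyp$ is analytic near $E$ and that Proposition~\ref{prop:J} applies at $E$.
Let $\dim\Vhyp(E)=2m>0$.
Extend $\Vhyp$ to a holomorphic subbundle over a small disc $D$ centered at $E$, on which $\omega$ is non-degenerate.
By the identity theorem it is invariant under every $T_w(z)$.
The disc does not depend on $w$.

Fix $w$.
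For $z\in D\setminus F_w$, the restriction of $T_w(z)$ to $\Vhyp(z)$ has no eigenvalue on the unit circle.
For non-real $z$ this is Lemma~\ref{lem:basic}(i).
For real $z$ it holds because $\Vhyp(z)\subset\ker\xi_w(z)$, by Proposition~\ref{prop:key}(ii).

Let $r(z)$ be the $m$-th smallest modulus of an eigenvalue of this restriction.
It is continuous on $D$, and $0<r\leq1$.
On $D\setminus F_w$ it is the spectral radius of $T_w(z)$ on the holomorphic subbundle of contracted vectors.
So $\log r$ is subharmonic there.
By continuity, it is subharmonic across the finite set $F_w$.

Take a circle $|z-E|=t$ inside $D$.
On one third of it we have $\im z\geq t/2$, and Lemma~\ref{lem:basic}(ii) bounds $-\log r$ from below there.
On the rest, $-\log r\geq0$.
The sub-mean value inequality gives
\[
-\log r(E)\geq\frac{t}{48(1+|E|+t)}\,s(w).
\]
The eigenvalues come in reciprocal pairs, so this proves the first claim.

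Let $S_k$ be the sum of the $k$ largest exponents on $\Vhyp(E)$, with $S_0=0$.
Let $w_n$ consist of the first $n$ random cells, and let $g_n$ be the restriction of $T_{w_n}(E)$.
By the first claim,
\[
\log\|\Lambda^mg_n\|\geq\log\operatorname{spr}(\Lambda^mg_n)\geq\log\operatorname{spr}(\Lambda^{m-1}g_n)+c\,s(w_n).
\]
Divide by $n$, and apply Theorem~\ref{thm:morris} and the law of large numbers.
We get $S_m\geq S_{m-1}+c\int s\,d\mu$.
So the $m$-th exponent is positive, and by symmetry none is zero.
\end{proof}

\section{Zero exponents in disordered wires}\label{sec:wires}

\subsection{Every representation occurs}
We prove Theorem~\ref{thm:realize}.
The operator will be $S+S^*$ for a unitary network $S$.
The passage between transfer and scattering matrices used below is standard; see for instance \cite{MSB}.

Let $\rho$ act on the complex space $M$, and let $M=M^+\oplus M^-$ be the eigenspace decomposition of the element $Z$ in Theorem~\ref{thm:satake}.
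Write $\Pi^\pm$ for the projections, and put $\sigma=\Pi^+-\Pi^-$.
The two eigenvalues of $\rho(Z)$ differ by $2i$, so $i\sigma\in\rho(\fs)+i\R$.

Give $M$ an inner product in which $\rho(\fk)$ is skew-Hermitian and $\rho(\fp)$ is Hermitian.
Since $\fk$ preserves $M^\pm$ and $\fp$ exchanges them, the group $G$ generated by $\exp\rho(\fs)$ preserves the form $|a|^2-|b|^2$ on $M^+\oplus M^-$.

For $g\in G$, the relation $(a',b')=g(a,b)$ therefore gives
\[
|a'|^2+|b|^2=|a|^2+|b'|^2.
\]
It follows that $(a,b')\mapsto(a',b)$ is a well-defined unitary operator $C(g)$ on $M$.
Both of its diagonal blocks are invertible, and $C(1)=1$.

Choose two elements that generate a dense subgroup of $G$ \cite{Kur}.
Let $g_k$ be the identity for even $k$.
For odd $k$, choose $g_k$ independently and uniformly from these two elements and the identity.
Put $C_k=C(g_k)$, and define a unitary operator on $\ell^2(\Z,M)$ by
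\[
(S\phi)_k=\Pi^+C_{k-1}\phi_{k-1}+\Pi^-C_{k+1}\phi_{k+1}.
\]
Then $H=S+S^*$ is a Hermitian block Jacobi operator with
\[
B_k=0,\qquad A_k=\Pi^-C_{k+1}+C_k^*\Pi^+.
\]
One of $C_k$ and $C_{k+1}$ is the identity.
So $A_k$ is block triangular with invertible diagonal blocks.
The pair $(A_{2l},A_{2l+1})$ depends only on $g_{2l+1}$.
After regarding $M$ as a real vector space, we have a model with three cells of two sites each.

Let $E=\lambda+\lambda^{-1}$ with $|\lambda|=1$ and $\lambda\neq\pm1$.
Since $H-E=S^{-1}(S-\lambda)(S-\lambda^{-1})$, the formal solutions of $H\phi=E\phi$ are the sums of formal eigenvectors of $S$ with eigenvalues $\lambda$ and $\lambda^{-1}$.

Suppose that $S\phi=\lambda\phi$.
Write $\phi_k=(a_k,b_k')$ and $C_k\phi_k=(a_k',b_k)$, and put $y_k=(a_k,b_k)$.
The eigenvalue equation says that $a_{k+1}=\lambda^{-1}a_k'$ and $b_{k+1}=\lambda b_k'$.
In other words,
\[
y_{k+1}=\lambda^{-\sigma}g_ky_k,\qquad\text{where }\lambda^\sigma=\lambda\Pi^++\lambda^{-1}\Pi^-.
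\]
For even $k$ we have $(\phi_k,A_{k-1}^*\phi_{k-1})=(y_k,\lambda^\sigma y_k)$.
Hence the non-random isomorphism
\[
(y,y')\mapsto(y+y',\ \lambda^\sigma y+\lambda^{-\sigma}y')
\]
conjugates the transfer matrix of the cell labelled by $g$ to
\[
\lambda^{-\sigma}g\lambda^{-\sigma}\ \oplus\ \lambda^{\sigma}g\lambda^{\sigma}\qquad\text{on }M\oplus M.
\]

On the first summand these matrices lie in $G\cdot\mathrm U(1)$, because $i\sigma\in\rho(\fs)+i\R$.
The group they generate contains $\lambda^{-\sigma}g\lambda^\sigma$ for each of the three labels $g$.
These elements generate a dense subgroup of $G$.
So $\fs_E$ acts on the first summand through $\rho(\fs)$.
Finally, all eigenvalues of the cell labelled by the identity lie on the unit circle.
By Proposition~\ref{prop:hyp}, $\Vhyp=0$ for all but finitely many $E\in(-2,2)$.\qed

\begin{example}
Take $\su(5,1)$ acting on $M=\Lambda^3\C^6$.
Then $M^+$ and $M^-$ both have dimension $10$, so there are as many right movers as left movers.
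The action on $M$ is irreducible, so $M$ does not split into smaller symmetry sectors.
Yet $8$ of the $20$ exponents on $M$ vanish, whereas the mechanism of odd time reversal accounts for two.
That the signature fails to count zero exponents in exterior powers was observed, for variations of Hodge structure, in \cite[\S5.1]{Fil}.
\end{example}

\subsection{The main result}
Let $F$ be the union of the finite exceptional sets in Propositions~\ref{prop:special}, \ref{prop:J} and~\ref{prop:hyp}.
It depends only on $\cB$.
Theorem~\ref{thm:groups} follows from those propositions, Corollary~\ref{cor:list} and \S\ref{sub:her}.
It remains to prove Theorem~\ref{thm:zero}.

\begin{theorem}\label{thm:count}
For $E\notin F$ the following three numbers are equal:
\begin{enumerate}
\item[(a)] the number of zero Lyapunov exponents;
\item[(b)] the multiplicity of the zero restricted weight of $\fs_E$ on $\Vher$;
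\item[(c)] the number $N(E)$.
\end{enumerate}
After enlarging $F$ by a finite set, they are locally constant on $\R\setminus F$.
\end{theorem}

\begin{proof}
The equality of (a) and (b) is given by \S\ref{sub:her} and Proposition~\ref{prop:hyp}.

Let $w$ be a word.
A power of $T_w(E)$ lies in the identity component of $G_E$, and its hyperbolic part is conjugate into $\exp\fa$.
This hyperbolic part fixes a subspace of $\Vher$ of dimension at least (b).
Hence (c) is at least (b).

Conversely, let $m$ be the number of positive exponents.
If $m=0$, then (a) equals $2W$ and there is nothing to prove.
Otherwise let $g_n=T_{w_n}(E)$ be the random product.
The $m$-th largest modulus of an eigenvalue of $g_n$ is at least
\[
\operatorname{spr}(\Lambda^mg_n)\,/\,\|\Lambda^{m-1}g_n\|.
\]
By Theorem~\ref{thm:morris}, almost surely this is $e^{n(\gamma_m+o(1))}$ along a subsequence.
So some word has at least $m$ eigenvalues outside the unit circle, and as many inside it.
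Hence (c) is at most $2W-2m$, which is (a).

Finally, (b) is the minimum, over $X\in\fg(E)$, of the number of eigenvalues of $X$ on $\Vher(E)$ with zero real part.
This is a semialgebraic function of $E$ with integer values.
So it has finitely many discontinuities, which we add to $F$.
\end{proof}

\subsection{Further remarks}
The set $F$ cannot be omitted.
Already for $W=1$, random polymer models have isolated energies at which the exponent vanishes \cite{JSS}.
Our results do not describe the groups at such energies, nor the real forms that act on $\Vhyp$.

We have also not addressed the spectral type.
For identity hopping, Kotani and Simon \cite{KS} identify the number of zero exponents with the multiplicity of the absolutely continuous spectrum at almost every energy.
For localization under the hypotheses recalled in the introduction, see \cite{MS}.

Invertibility of the hopping is essential to Lemma~\ref{lem:basic}(iii).
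It ensures that the eigenvalues have just two growth rates at infinity, and this is what places $\nu$ in the Lie algebra.

\begin{question}
Suppose that the hopping matrices are singular, or that the model is a Dirac system whose channels have different velocities.
Can a representation outside Table~\ref{tab} carry zero exponents on an interval of energies, with unbounded transfer matrices?
\end{question}

\end{document}
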